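\documentclass[11pt]{article}
\usepackage[a4paper,margin=2.3cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[colorlinks=true]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\newcommand{\D}{\mathbb D}
\newcommand{\HH}{\mathbb H}
\newcommand{\T}{\mathbb T}
\newcommand{\ve}{\varepsilon}
\newcommand{\rr}{\mathrm r}
\newcommand{\Vol}{\mathrm{Vol}}
\newcommand{\diam}{\operatorname{diam}}
\newcommand{\osc}{\operatorname{osc}}
\newcommand{\len}{\operatorname{len}}
\newcommand{\dd}{\,\mathrm d}

\title{Convergence of nearest-neighbour peeling explorations\\ of the Brownian half-plane}
\author{Claude}
\date{Autonomous unpublished manuscript}

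\begin{document}
\maketitle

\begin{abstract}
Mourichoux and Riera proved that the curves traced by nearest-neighbour peeling explorations of the Brownian half-plane are tight as the radius of the hulls goes to zero. We prove that they converge, and that the limit depends on the algorithm only through a drift $c\in\R$. For $c=0$ the limit is an independent SLE$_6$. For every $c$, it is the only way to glue two drifted $3/2$-stable looptrees of Brownian disks, with H\"older boundaries, into a Brownian half-plane. For $c\neq0$, the curve is not independent of the Liouville field in any embedding. This disproves its conjectured description as a massive SLE$_6$ on an independent surface.
\end{abstract}
\tableofcontents

\section{Introduction}

The Brownian half-plane $\mathfrak H$ is the random metric space which describes large uniform planar maps near a point of their boundary \cite{BMR,GMuihpq}. Le Gall and Riera \cite{LGR} showed that removing the hull of radius $\ve$ around a boundary point leaves another Brownian half-plane, independent of the hull. By iterating this operation, Mourichoux and Riera \cite{MR} obtained a continuous version of the peeling process of planar maps. In a \emph{nearest-neighbour} exploration, each hull is centred on the arc exposed by the previous one, at a relative position $U_k\in[0,1]$. Joining the centres by geodesics gives a curve $\Gamma^{(\ve)}$.

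In \cite{MR}, the $U_k$ are i.i.d., independent of $\mathfrak H$, with mean $1/2+d\ve^\vartheta$. If $\vartheta<1$ and $d\neq0$, the limiting curve runs along the boundary \cite[Corollary 9.2]{MR}. In all other cases, the main result \cite[Theorem 9.1]{MR} says that the curves $\Gamma^{(\ve)}(\ve^{-3}\,\cdot)$ are tight, and that their left and right boundary length processes converge to
\begin{equation}\label{eq:LR}
L_t=S^\ell_t+ct,\qquad R_t=S^\rr_t-ct .
\end{equation}
Here $S^\ell,S^\rr$ are independent $3/2$-stable processes without upward jumps, $c=2d/3$ if $\vartheta=1$, and $c=0$ if $\vartheta>1$. Uniqueness of the limiting curve is left open there. The authors expect SLE$_6$ when $c=0$. When $c\neq0$, they conjecture a massive SLE$_6$ drawn on an independent $\sqrt{8/3}$-Liouville quantum gravity (LQG) surface, and they suggest that mating of trees may have a drifted version. The present article answers these questions.

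Our first result, Theorem \ref{th:conv}, is the convergence in distribution of the half-plane decorated by $\Gamma^{(\ve)}(\ve^{-3}\,\cdot)$, jointly with the boundary lengths, the volume and the discovered hulls. The algorithm may depend on the whole past of the exploration. We only ask that its conditional drift be asymptotically constant, see \eqref{eq:H}. The law of the limit depends only on $c$, and can be described as follows.
\begin{itemize}
\item If $c=0$, it is SLE$_6$ on an independent Brownian half-plane, in quantum natural time.
\item For every $c$, it is the limit as $\tau\to0$ of \emph{shifted SLE$_6$}: run SLE$_6$ for quantum natural time $\tau$, push the tip along the boundary by quantum length $c\tau$, and repeat.
\end{itemize}
Together with \cite[Corollary 9.2]{MR}, this gives convergence of the curve for all $(d,\vartheta)$.

Our second result, Theorem \ref{th:glue}, is a drifted mating theorem. Attach a Brownian disk to each jump of $(L,R)$. There is exactly one way to glue these disks according to $(L,R)$, with H\"older boundary curves, so that the outcome is distributed as a Brownian half-plane. The glued space and its curve are measurable functions of the pieces.

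Our third result, Theorem \ref{th:dep}, is that for $c\neq0$ the range of the curve is not independent of the LQG field, whatever embedding is chosen. The conjecture of \cite{MR} therefore fails, for any definition of massive SLE$_6$ that does not involve the field. We do not exclude a mass built from the field, as Liouville dynamical percolation \cite{GHSS} would suggest, and we do not treat near-critical percolation on maps.

Let us place these results in the literature. For $c=0$, the mating of two looptrees of disks is due to Duplantier, Miller and Sheffield \cite{DMS}. Gwynne and Miller characterized it by a Markov property \cite{GMchar}, and deduced the convergence of critical percolation on quadrangulations \cite{GMperc}. McEnteggart, Miller and Qian \cite{MMQ} proved uniqueness of the welding under geometric conditions on the curves. These theorems do not apply directly when $c\neq0$. Nor can the drift be removed by a change of measure, since the laws of \eqref{eq:LR} for different $c$ are singular. This mirrors the singularity of near-critical interfaces on the triangular lattice \cite{NW,GPS}.

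The proof compares an arbitrary gluing with a shifted SLE$_6$ made of the same disks. The key observation is that all the shifts go in the same direction. They can therefore only decrease a one-arm supermartingale, of the kind used in \cite{LSW}. It follows that a given path meets shifted SLE$_6$ in few places, uniformly in $\tau$. The path can then be copied into any other gluing at negligible cost. Distances in that gluing are thus smaller, and equality in law forces equality. Counting the places where a path meets an interface is an idea from \cite{GMglue,MMQ}, and passing from an inequality to an equality by comparing laws is a familiar device in Brownian geometry.

\subsubsection*{Organisation of this paper}
Section \ref{sec:pre} recalls the results we use and defines gluings. Section \ref{sec:sle} introduces shifted SLE$_6$. Section \ref{sec:lim} shows that subsequential limits are gluings, and Section \ref{sec:comp} contains the comparison. Theorems \ref{th:glue} and \ref{th:conv} are proved in Section \ref{sec:main}, and Theorem \ref{th:dep} in Section \ref{sec:dep}.

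\section{Preliminaries}\label{sec:pre}

A \emph{decorated space} $(X,d,\mu,\Lambda,\Gamma)$ is a boundedly compact length space with a locally finite measure and two continuous curves, rooted at $\Lambda(0)=\Gamma(0)$. We consider such spaces up to isometry, with the local Gromov--Hausdorff--Prokhorov--uniform (GHPU) topology. Two facts from \cite{GMuihpq} will be needed. If the spaces without $\Gamma$ are tight, then tightness follows from local equicontinuity of the curves $\Gamma$. A convergent sequence can be embedded in one boundedly compact space, where the spaces converge locally in the Hausdorff sense, the measures vaguely, and the curves locally uniformly. The letter $C$ denotes constants that may change from line to line.

\subsection{Peeling explorations}
The law of the Brownian half-plane $(\mathfrak H,D,\Vol,\Lambda)$ is invariant under translation and reversal of its boundary curve $\Lambda:\R\to\mathfrak H$. By \cite[Lemma 3.1]{MR},
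\begin{equation}\label{eq:tail}
\P\big(\diam\Lambda([u,u+r])>x\sqrt r\big)\le Ce^{-x^2/C}.
\end{equation}
A free Brownian disk of perimeter $\ell$ carries a boundary curve, which is a simple loop of duration $\ell$. In both spaces, the volume has full support and does not charge the boundary.

Set $\mathfrak H^{(0)}=\mathfrak H$. At step $k$ we remove from $\mathfrak H^{(k-1)}$ the hull $\mathsf K_k$ of radius $\ve$ around the root $\mathbf x_{k-1}$, and we call $\mathfrak H^{(k)}$ what is left. Both pieces get their intrinsic metrics, so their inclusions in $\mathfrak H$ are $1$-Lipschitz. The hull covers the arc $\Lambda^{(k-1)}([-X^\ell_k,X^\rr_k])$ and exposes a new arc of length $Z_k$. Its boundary curve starts at $\mathbf x_{k-1}$ and goes first to the left. The algorithm, which may depend on $\ve$, chooses $U_k\in[0,1]$ as a function of $\mathsf K_1,\dots,\mathsf K_k$ and of independent randomness. The new root $\mathbf x_k$ splits the new arc into lengths $Y^\ell_k=U_kZ_k$ and $Y^\rr_k=(1-U_k)Z_k$. Thus, for $v\ge0$,
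\begin{equation}\label{eq:step}
\Lambda^{(k)}(-Y^\ell_k-v)=\Lambda^{(k-1)}(-X^\ell_k-v),\qquad \Lambda^{(k)}(Y^\rr_k+v)=\Lambda^{(k-1)}(X^\rr_k+v).
\end{equation}
During $[k-1,k]$, the curve $\Gamma^{(\ve)}$ follows a geodesic of length $\ve$ from $\mathbf x_{k-1}$ to $\mathbf x_k$ in $\mathsf K_k$.

Let $\mathcal F_k=\sigma(\mathsf K_j,U_j:j\le k)$. By \cite{LGR} and \cite[Sections 3--4]{MR}, $\mathfrak H^{(k)}$ is a Brownian half-plane independent of $\mathcal F_k$. The variable $Z_k$ is exponential with mean $2\ve^2/3$. The variables $X_k^\ell$ and $X_k^\rr$ have the same law, with
\begin{equation}\label{eq:lap}
\E[e^{-\lambda X_k^\ell}]=\big(1+\ve\sqrt{2\lambda/3}\big)e^{-\ve\sqrt{2\lambda/3}} .
\end{equation}
Let $S^\ell,S^\rr$ be independent centred stable processes with L\'evy measure $(3\sqrt{6\pi})^{-1}|x|^{-5/2}\mathbf 1_{x<0}\dd x$. Write $t_i$ and $-\ell_i$, $i\ge1$, for the times and sizes of their jumps, listed by decreasing $e^{-t_i}\ell_i$. Given these processes, let $\D_i$ be independent free Brownian disks of perimeters $\ell_i$, with volume measures $\Vol_i$ and boundary curves $\partial_i$.

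\begin{theorem}[{\cite[Theorem 6.6]{MR}}]\label{th:MR}
For any algorithm, $\sum_{k\le t\ve^{-3}}(\ve^2/3-X_k^\ell,\ \ve^2/3-X^\rr_k)$ converges in distribution to $(S^\ell,S^\rr)$ for the local $J_1$ topology. Jointly, the hull which produces the $i$-th jump converges to $\D_i$, and the discovered volume converges to $\sum_{t_i\le t}\Vol_i(\D_i)$.
\end{theorem}

Our only assumption on the algorithm is that, for some $c\in\R$ and a deterministic $o(1)$,
\begin{equation}\label{eq:H}
\sup_{k\ge1}\Big|\ve^{-3}\,\E\big[Y^\ell_k-\ve^2/3\mid\mathcal F_{k-1}\big]-c\Big|\le o(1)\qquad\text{as }\ve\to0 .
\end{equation}
It holds for the algorithms of \cite{MR} with $\vartheta\ge1$ or $d=0$, with $c$ as in \eqref{eq:LR}. Put
\[
(L^\ve_t,R^\ve_t)=\sum_{k\le t\ve^{-3}}(Y^\ell_k-X^\ell_k,\ Y^\rr_k-X^\rr_k).
\]
The martingale parts of $\sum Y_k^\ell$ and $\sum Y_k^\rr$ have variance $O(\ve)$ on this time scale. Hence $(L^\ve,R^\ve)$ converges to the pair $(L,R)$ of \eqref{eq:LR}, jointly with Theorem \ref{th:MR}.

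\subsection{Gluings}
Fix an integer $T\ge1$, and keep only the indices $i$ with $t_i\le T$. Let $\D_0$ be an independent Brownian half-plane, with volume $\Vol_0$ and boundary curve $\partial_0$. It plays the role of the region unexplored at time $T$. We call $\mathscr D=((L,R)|_{[0,T]},(\D_i)_{i\ge0})$ the \emph{data}. Let $\T$ be $[0,T]$ with an extra point $t_i-$ inserted just before each $t_i$. At that point, processes are given by their left limits.

\begin{definition}\label{def:glue}
A decorated space $(X,d,\mu,\Lambda,\Gamma)$, with $\Gamma$ defined on $[0,T]$, is a \emph{gluing} of $\mathscr D$ if there are $1$-Lipschitz maps $\iota_i:\D_i\to X$ and curves $\Lambda_t:\R\to X$, $t\in\T$, with the following properties.
\begin{itemize}
\item[(G1)] We have $\Lambda_0=\Lambda$, $\Lambda_t(0)=\Gamma(t)$, and for $s<t$ in $\T$,
\[
\Lambda_t(y-L_t)=\Lambda_s(y-L_s)\ \text{ if } y\le\inf_{[s,t]}L,\qquad \Lambda_t(R_t-y)=\Lambda_s(R_s-y)\ \text{ if } y\le\inf_{[s,t]}R .
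\]
\item[(G2)] We have $\iota_0\circ\partial_0=\Lambda_T$. For $i\ge1$ and $u\in[0,\ell_i]$, the point $\iota_i(\partial_i(u))$ equals $\Lambda_{t_i-}(-u)$ if $L$ jumps at $t_i$, and $\Lambda_{t_i-}(\ell_i-u)$ if $R$ does.
\item[(G3)] We have $\mu\ge\sum_{i\ge0}(\iota_i)_*\Vol_i$.
\item[(G4)] For all $\alpha<1/2$ and $M>0$, there is $\mathsf H=\mathsf H(\alpha,M)<\infty$ such that $d(\Lambda_t(u),\Lambda_t(v))\le\mathsf H|u-v|^\alpha$ for all $t\in\T$ and $u,v\in[-M,M]$.
\end{itemize}
\end{definition}
Informally, $\Lambda_t$ is the boundary of the unexplored region at time $t$. Conditions (G1) and (G2) say that the disks are arranged along the looptrees coded by $L$ and $R$. No injectivity and no Markov property are required. We will not need the maps $\iota_i$ and $\Lambda_t$ to be measurable.

\subsection{Liouville quantum gravity}
Let $\gamma=\sqrt{8/3}$ and $Q=2/\gamma+\gamma/2$. Let $(\HH,h,0,\infty)$ be a $\gamma$-quantum wedge, with metric $D_h$, area $\mu_h$ and boundary length $\nu_h$. Write $\Lambda_h$ for the parametrization of $\R$ by $\nu_h$. With suitable multiplicative normalizations of these objects and of quantum natural time, the following holds.
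\begin{itemize}
\item[(Q1)] $(\overline\HH,D_h,\mu_h,\Lambda_h)$ is a Brownian half-plane, and it is the completion of the length space $(\HH,D_h)$. Quantum disks of given perimeter are free Brownian disks \cite{MS2,GMuihpq}. The law of the wedge is unchanged if the marked point $0$ is moved by a fixed quantum length \cite[Proposition 1.7]{Sh}.
\item[(Q2)] There is a constant $\chi\in(0,1]$ with the following property. Almost surely, for every compact $K\subset\HH$ and $\kappa>0$, there is $C$ such that $|z-w|\le CD_h(z,w)^\chi$ and $\mu_h(B_r(z))\le Cr^{4-\kappa}$ for $z,w\in K$ and $r\le1/C$. Here $B_r(z)$ is a $D_h$-ball. See \cite{MS2,AFS} and \cite[Section 2.4]{GMS}.
\item[(Q3)] Run an independent SLE$_6$ up to quantum natural time $T$. Its boundary length process is $(S^\ell,S^\rr)$. Given this process, the bubbles cut out are independent quantum disks of perimeters $\ell_i$, and the unexplored domain $\mathcal H_T$ is an independent $\gamma$-quantum wedge. See \cite[Theorem 1.18, Corollary 1.19]{DMS}, and \cite{GMperc} for the metric formulation. The curve has zero area.
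\end{itemize}
In (Q3), the boundary length process records where the curve meets its past. Precisely, let $\Lambda_t$ be the parametrization of $\partial\mathcal H_t$ by quantum length from the tip, which is continuous. Obtain $\Lambda_{t_i-}$ by inserting the boundary of the $i$-th bubble at the tip of $\Lambda_{t_i}$. Then (G1) and (G2) hold with $c=0$. Moreover, a point of $\partial\mathcal H_s$ visited during $[s,t]$ is of the form
\begin{equation}\label{eq:visit}
\Lambda_s(u),\qquad \inf_{[s,t]}L-L_s\le u\le R_s-\inf_{[s,t]}R .
\end{equation}

\section{Shifted SLE$_6$}\label{sec:sle}
Exchanging left and right turns $c$ into $-c$, so we assume $c\ge0$ from now on. Let $\tau=2^{-n}$ for some $n\ge1$. Shifted SLE$_6$ is built on the wedge by repeating two moves until time $T$.
\begin{itemize}
\item In the unexplored domain, run an SLE$_6$ from the tip towards $\infty$, with fresh randomness, for quantum natural time $\tau$.
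\item Move the tip instantly to the right, along the boundary of the unexplored domain, by quantum length $c\tau$.
\end{itemize}
We write $\mathcal H_t$ for the unexplored domain, $\Lambda^\tau_t$ for its boundary curve, and $\Gamma^\tau(t)=\Lambda_t^\tau(0)$. The set visited at time $t$ is $\eta_t=\Lambda^\tau_t([-c\tau,0])$ if $t$ is a shift time, and $\eta_t=\{\Gamma^\tau(t)\}$ otherwise. The \emph{trace} is $\bigcup_{t\le T}\eta_t$. When a continuous curve is needed, we go through the $k$-th SLE arc and the $k$-th boundary arc during $[(k-1)\tau,k\tau]$.

Applying (Q1) and (Q3) at each step gives the following description. The boundary length process is
\[
L_t^\tau=S_t^\ell+c\tau\lfloor t/\tau\rfloor,\qquad R_t^\tau=S_t^\rr-c\tau\lfloor t/\tau\rfloor .
\]
The components of the complement of the trace in $\HH$ are the bubbles $O_i$, $i\ge1$, and $O_0=\mathcal H_T$. Their completions $\D_i$ for the intrinsic metric, together with $(S^\ell,S^\rr)$, have \emph{exactly} the joint law used to define $\mathscr D$. Let $\iota_i^\tau:\D_i\to\overline{O_i}$ be the natural maps. Then (G1), (G2) and \eqref{eq:visit} hold with $(L^\tau,R^\tau)$ in place of $(L,R)$, and (G3) holds with equality. For deterministic $t$, the surface $\mathcal H_t$ is a Brownian half-plane.

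The next bound holds conditionally on the field, and is uniform in $c$ and $\tau$.

\begin{lemma}\label{lem:arm}
For $z\in\HH$ and $r>0$, the conditional probability given $h$ that the trace comes within Euclidean distance $r$ of $z$ is at most $2(2r/\operatorname{Im}z)^{1/384}$.
\end{lemma}
\begin{proof}
Condition on $h$, and use capacity time in this proof. Quantum natural time and quantum length are determined by $h$ and the past of the curve. So the Loewner maps $g_t$ are driven by $W=\sqrt6B+A$, where $B$ is a Brownian motion and $A$ is adapted, nondecreasing, and moves only by finitely many jumps. Until $z$ is swallowed, put
\[
\theta_t=\arg(g_t(z)-W_t),\qquad\Upsilon_t=\frac{\operatorname{Im}g_t(z)}{|g_t'(z)|},\qquad \dd s=\frac{\sin^2\theta_t}{|g_t(z)-W_t|^2}\dd t .
\]
By It\^o's formula, $\dd\log\Upsilon=-4\dd s$, and between jumps $\theta$ has generator $\mathcal L=3\partial_\theta^2+2\cot\theta\,\partial_\theta$ in the time $s$. The function $f(\theta)=1+\cos^{1/6}(\theta/2)$ is decreasing on $(0,\pi)$, takes values in $[1,2]$, and satisfies
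\[
\mathcal Lf=-\tfrac1{24}\big(5+\tfrac12\tan^2(\theta/2)\big)\cos^{1/6}(\theta/2)\le-\tfrac1{48}\le-\tfrac1{96}f .
\]
A jump of $A$ increases $\theta$ and leaves $\Upsilon$ unchanged. Hence $\Upsilon^{-1/384}f(\theta)$ is a nonnegative local supermartingale, started below $2(\operatorname{Im}z)^{-1/384}$. The distance from $z$ to the trace does not change after $z$ is swallowed, so by Koebe's theorem it is at least $\frac12\inf\Upsilon$. The maximal inequality concludes the proof.
\end{proof}

\section{Subsequential limits are gluings}\label{sec:lim}
In this section we treat two families at once: peeling explorations satisfying \eqref{eq:H} as $\ve\to0$, and shifted SLE$_6$ as $\tau\to0$. We drop the superscripts $\ve$ and $\tau$. For the peeling, $\Lambda_t$ is the curve $\Lambda^{(\lfloor t\ve^{-3}\rfloor)}$ seen in $\mathfrak H$. In both cases, the identities of (G1) hold when $y$ is below the relevant infimum by at least $\zeta$. Here $\zeta=0$ for shifted SLE$_6$, and $\zeta=\max_{k\le T\ve^{-3}}Z_k$ for the peeling, by \eqref{eq:step}.

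\begin{lemma}\label{lem:holder}
For all $\alpha<1/2$ and $M>0$, the best constants $\mathsf H(\alpha,M)$ in \textup{(G4)} are tight.
\end{lemma}
\begin{proof}
Fix $\kappa\in(0,1/6)$ and let $\mathcal Q_k=2^{-k}\mathbb Z\cap[0,T]$. For the peeling, let $k_0$ be the least integer with $2^{-k_0}\le\ve^3$. For shifted SLE$_6$, let $k_0=\infty$. We claim that there is a tight variable $G\ge1$ such that:
\begin{itemize}
\item[(a)] $\diam\Lambda_t([u,u+2^{-2k/3}])\le G(1+|u|)2^{(\kappa-1/3)k}$ for $k\ge0$, $t\in\mathcal Q_k$ and $u\in\R$;
\item[(b)] $L_t-\inf_{[s,t]}L+\zeta\le G2^{(\kappa-2/3)k}$ for $1\le k\le k_0$, $s\in\mathcal Q_{k-1}$ and $t=s+2^{-k}\le T$, and likewise for $R$.
\end{itemize}
For deterministic $t$, the curve $\Lambda_t$ is a $1$-Lipschitz image of the boundary of a Brownian half-plane. So (a) follows from \eqref{eq:tail} and a union bound.

For (b), let $N$ be $L^\ve$ in the first case and $S^\ell$ in the second. With $\lambda=\frac122^{2k/3}$ and $k\le k_0$, we have $\E[\exp\lambda(N_{s+2^{-k}}-N_s)]\le C$. For $S^\ell$ this is scaling. For the peeling we have $\frac12\le\lambda\le\ve^{-2}$, and the interval contains at most $3\cdot2^{-k}\ve^{-3}$ steps. By \eqref{eq:lap}, \eqref{eq:H} and $Y^\ell_j\le Z_j$, each step satisfies
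\[
\E[e^{\lambda(Y_j^\ell-X_j^\ell)}\mid\mathcal F_{j-1}]\le\E[e^{-\lambda X^\ell_j}]+\E[e^{\lambda Y_j^\ell}-1\mid\mathcal F_{j-1}]\le1+C\lambda^{3/2}\ve^3 .
\]
By a union bound, all dyadic increments of $N$ of level $k\le k_0$ are bounded above by $G2^{(\kappa-2/3)k}$. Summing over levels bounds $N_t-\inf_{[s,t]}N$ in the same way. The shifts in $(s,t]$ add at most $c2^{-k}$, and for the peeling $\zeta=O(\ve^2\log(1/\ve))$ in probability. This proves (b), after enlarging $G$.

Now let $t\in\mathcal Q_m$ with $m\le k_0$, and let $t^k$ be the last point of $\mathcal Q_k$ in $[0,t]$. Fix $n\ge0$. By (b), the left ray of $\Lambda_t$, read from the tip, is made of one sub-arc of $\Lambda_{t^k}([-G2^{(\kappa-2/3)k},0])$ for each $k=m,\dots,n+1$, followed by a terminal part of the left ray of $\Lambda_{t^n}$. By (a), the $k$-th arc has diameter at most $CG^32^{(2\kappa-1/3)k}$. Hence, for $u,v\in[-M,0]$ with $|u-v|\le2^{-2n/3}$,
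\[
D(\Lambda_t(u),\Lambda_t(v))\le CG^3\big(1+M+\osc_{[0,T]}L\big)2^{(2\kappa-1/3)n}.
\]
The right ray is treated in the same way. This is the desired bound with $\alpha=1/2-3\kappa$, at dyadic times of level at most $k_0$. These times cover all the steps of the peeling. For shifted SLE$_6$ and any $t\in\T$, every compact arc of $\Lambda_t$ with parameters away from $0$ is an arc of $\Lambda_s$ for some dyadic $s$ close to $t$, by (G1). Continuity of $\Lambda_t$ at $0$ completes the proof.
\end{proof}

Taking $y$ as large as possible in (G1) gives, for $M$ large enough,
\begin{equation}\label{eq:tip}
D(\Lambda_s(0),\Lambda_t(0))\le2\mathsf H\big(\zeta+\min(\osc_{[s,t]}L,\osc_{[s,t]}R)\big)^\alpha .
\end{equation}
The same bound holds in any gluing, with $\zeta=0$. Since $S^\ell$ and $S^\rr$ have no common jump, \eqref{eq:tip} shows that the exploration curves are asymptotically equicontinuous in probability. In particular, the decorated spaces are tight.

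\begin{proposition}\label{prop:lim}
Consider the decorated space with its curve stopped at time $T$, jointly with the boundary length processes, the hulls or bubbles, and the region unexplored at time $T$. Every subsequential limit has the form $(\mathbf X,\mathscr D)$, where $\mathscr D$ has the law of the data and $\mathbf X$ is almost surely a gluing of $\mathscr D$. Without its curve $\Gamma$, the space $\mathbf X$ is a Brownian half-plane.
\end{proposition}
\begin{proof}
The law of $\mathscr D$ is identified by Theorem \ref{th:MR} and the Markov property, or by Section \ref{sec:sle}. The last assertion holds before taking the limit. We index the sequence by $n$. By Skorokhod's theorem, along a further subsequence, we may assume that all these variables converge almost surely. We may also assume that $\zeta\to0$, and that the constants of Lemma \ref{lem:holder} converge for rational $\alpha$ and $M$. We then argue for a fixed outcome, embedding each convergent sequence of spaces in a common space.

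Choose time changes $\lambda_n$ of $[0,T]$, tending to the identity, such that $(L^n,R^n)\circ\lambda_n\to(L,R)$ uniformly. For large $n$, the $i$-th hull or bubble is discovered at time $\lambda_n(t_i)$. Fix a non-principal ultrafilter. Along it, define $\Lambda_t$ as the limit of $\Lambda^n_{\lambda_n(t)}$, define $\Lambda_{t_i-}$ as the limit of $\Lambda^n_{\lambda_n(t_i)-}$, and define $\iota_i$ as the limit of the inclusion maps. All these maps are locally equicontinuous and send the root to a bounded set. So the limits exist and are locally uniform, the $\iota_i$ are $1$-Lipschitz, and (G4) holds.

The identities of (G1) pass to the limit for $y$ strictly below the infimum, and extend by continuity. The same goes for (G2): the boundary curve of the $i$-th hull agrees with an arc of $\Lambda^n_{\lambda_n(t_i)-}$, outside a parameter interval whose length tends to $0$. Finally, distinct pieces overlap in sets of zero volume. The inequality of (G3), restricted to finitely many indices, thus holds for each $n$ and passes to the limit.
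\end{proof}

\section{Comparison of a gluing with shifted SLE$_6$}\label{sec:comp}
Fix the data $\mathscr D$. By Section \ref{sec:sle} and disintegration, for each $\tau$ we can realize a shifted SLE$_6$ whose stable processes and pieces $\D_i$ are those of $\mathscr D$. Note that $|L-L^\tau|\le c\tau$ and $|R-R^\tau|\le c\tau$. We set
\[
a=\chi/384,\qquad\kappa=a/100,\qquad\alpha=1/2-\kappa,\qquad\delta=\tau^{1/3},\qquad\rho=\delta^{2-\kappa},
\]
so that $\rho^\alpha=o(\delta^{1-3\kappa})$.

Let $T_1<\dots<T_{N-1}$ be the times $t_i$ with $\ell_i>\delta^2$, and let $T_0=0$, $T_N=T$. They cut $[0,T]$ into the intervals $J_j=[T_{j-1},T_j)$, the last one being closed. The $j$-th \emph{block} is $E_j=\bigcup_{t\in J_j}\eta_t$. Its closure is $E_j\cup\{\Gamma^\tau(T_j)\}$, which is contained in $E_j\cup E_{j+1}$ for $j<N$.

\begin{lemma}\label{lem:levy}
There is a constant $C_0$ such that, almost surely, for all small $\tau$:
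\begin{itemize}
\item[\textup{(i)}] the oscillations of $L,R,L^\tau,R^\tau$ on each $J_j$ are at most $\rho$;
\item[\textup{(ii)}] each $j\le N$ is within $\delta^{-\kappa}$ of an index $j'$ such that the disk discovered at time $T_{j'}$ is \emph{round}, meaning that its diameter is at most $C_0\delta$ and its volume is at least $\delta^4/C_0$.
\end{itemize}
\end{lemma}
\begin{proof}
Continue the processes beyond time $T$. For each $j$, consider the duration of $J_j$ divided by $\delta^3$, the oscillation of $(S^\ell,S^\rr)$ on $J_j$ divided by $\delta^2$, and the disk at time $T_j$ rescaled by $\delta^{-1}$. These triples are i.i.d., and their law does not depend on $\delta$. The first entry is exponential. The second is the oscillation of a L\'evy process with bounded jumps up to an independent exponential time. Both have moments of all orders. For large $C_0$, each disk is round with a fixed positive probability. Outside an event of probability $O(\tau)$ we have $\delta^{-2}\le N\le\delta^{-4}$. A union bound and the Borel--Cantelli lemma give the result.
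\end{proof}

For a path $P$ in the open half-plane $\HH$, let $n(P)$ be the number of blocks that it meets, and $\len(P)$ its $D_h$-length. Define the penalized distance
\[
D_\tau(z,w)=\inf\big\{\len(P)+\delta^{1-3\kappa}(n(P)+1):\ P\text{ joins $z$ to $w$ in }\HH\big\}\ \ge D_h(z,w).
\]
We will show that the penalty is negligible, and that $D_\tau$ dominates the distance in every gluing.

\begin{proposition}\label{prop:cheap}
For every $q>0$, as $\tau\to0$,
\[
I_\tau:=\iint_{B_q(0)^2}1\wedge(D_\tau-D_h)\dd\mu_h\dd\mu_h\longrightarrow0\quad\text{in probability.}
\]
\end{proposition}
\begin{proof}
The statement concerns laws only, so we may use the same field $h$ for all $\tau$. Let $\mathcal G_\tau$ be the event that (i) and (ii) hold and that every $\overline{E_j}$ has $D_h$-diameter at most $\delta^{1-3\kappa}$. By Lemmas \ref{lem:holder} and \ref{lem:levy} and by \eqref{eq:tip}, $\P(\mathcal G_\tau)\to1$. Condition on $h$. By (Q1) and dominated convergence, it is enough to show that for each fixed rectifiable path $P$ in $\HH$,
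\begin{equation}\label{eq:count}
\delta^{1-3\kappa}\,\E[n(P)\mathbf 1_{\mathcal G_\tau}\mid h]\longrightarrow0 .
\end{equation}
Constants may now depend on $h$ and $P$. Put $r=3\delta^{1-4\kappa}$ and cut $P$ into $O(1/r)$ arcs of length at most $r$. By (Q2), each arc has Euclidean diameter at most $Cr^\chi$. By Lemma \ref{lem:arm}, the expected number of arcs which meet the trace is at most $Cr^{a-1}$.

Work on $\mathcal G_\tau$, and suppose that one of the arcs meets $E_j$. The closures of consecutive blocks intersect. So the round bubble given by (ii) lies in the ball of radius $2r$ around the starting point of that arc. Bubbles are disjoint, so by (Q2) this ball contains at most $Cr^{4-\kappa}\delta^{-4}\le C\delta^{-17\kappa}$ round bubbles. Each of them accounts for at most $3\delta^{-\kappa}$ indices $j$. The left-hand side of \eqref{eq:count} is therefore at most
\[
C\delta^{1-21\kappa}r^{a-1}\le C\delta^{a-17\kappa-4a\kappa},
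\]
which tends to $0$.
\end{proof}

\begin{proposition}\label{prop:comp}
Almost surely, the following holds for every gluing of $\mathscr D$. For all small enough $\tau$, and all interior points $x\in\D_i$ and $x'\in\D_{i'}$ with $i,i'\ge0$,
\[
d(\iota_i(x),\iota_{i'}(x'))\le D_\tau(\iota^\tau_i(x),\iota^\tau_{i'}(x')).
\]
\end{proposition}
\begin{proof}
Let $M=1+4c+\osc_{[0,T]}L+\osc_{[0,T]}R$. Let $\mathsf H=\mathsf H(\alpha,M)$ be the constant of the gluing, and put $\varpi=\mathsf H\rho^\alpha$. Take $\tau$ so small that Lemma \ref{lem:levy} applies and $c\tau\le\rho\le1$. In this proof, $C$ is an absolute constant. Set $p_j=\Gamma(T_{j-1})$. By \eqref{eq:tip} and continuity,
\begin{equation}\label{eq:block}
d(\Gamma(s),p_j)\le2\varpi\qquad\text{for }s\in[T_{j-1},T_j].
\end{equation}

\emph{Step 1: tracing back a boundary point.} Let $t\in\T$, and suppose that $z=\Lambda_t^\tau(u)$ lies in $\HH$. We claim that there is $s\in[0,T]$ such that
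\begin{equation}\label{eq:birth}
z\in\eta_s\qquad\text{and}\qquad d(\Lambda_t(u),\Gamma(s))\le C\varpi ,
\end{equation}
and that we can take $s<t$ when $t$ is one of the times $t_i$.

If $u=0$ and $t=t_i-$, take $s=t_i$. Otherwise, suppose that $u\le0$; the case $u\ge0$ is the same with $R$ in place of $L$. If $u=0$ and $t=t_i$, we use the side on which the jump occurs. Put $y=L_t^\tau+u$. Since $z\notin\R$, (G1) forces $y>\inf_{[0,t]}L^\tau$. Let $s$ be the supremum of the times before $t$ at which $L^\tau<y$. Then
\[
L^\tau_{s-}\le y\le\inf_{[s,t]}L^\tau .
\]
The only upward jumps of $L^\tau$ are the shifts. Hence $0\le L_s^\tau-y\le c\tau$, and $z=\Lambda_s^\tau(y-L_s^\tau)\in\eta_s$. If $t=t_i$, the display rules out $s=t$. Now let $y'=y-c\tau$, so that $y'\le\inf_{[s,t]}L$. In the gluing, (G1) gives $\Lambda_t(y'-L_t)=\Lambda_s(y'-L_s)$. Since $|y'-L_t-u|\le2c\tau$ and $|y'-L_s|\le3c\tau$, the claim follows from (G4).

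\emph{Step 2: blocks through a common point.} Say that $j$ and $j'$ are \emph{neighbours} if $d(p_j,p_{j'})\le C_1\varpi$, for a large absolute constant $C_1$. Consecutive indices are neighbours by \eqref{eq:block}. For $z\in\HH$, we claim that $\mathcal J(z)=\{j:z\in E_j\}$ is connected for this relation.

Let $j\in\mathcal J(z)$ be different from the minimum. Then $z$ is visited both before $T_{j-1}$ and during $J_j$, so it lies on $\partial\mathcal H_{T_{j-1}}$. By \eqref{eq:visit}, $z=\Lambda^\tau_{T_{j-1}}(u)$ with $|u|\le\rho$. Step 1 gives $s<T_{j-1}$ with $z\in\eta_s$ and $d(p_j,\Gamma(s))\le C\varpi$. The index $j'$ such that $s\in J_{j'}$ is then a neighbour of $j$ in $\mathcal J(z)$, and $j'<j$. The claim follows by induction.

\emph{Step 3: copying a path.} Let $P$ be a rectifiable path in $\HH$ from $\iota_i^\tau(x)$ to $\iota_{i'}^\tau(x')$. Its endpoints are not on the trace. We build a weighted multigraph. Its vertices are $x$, $x'$, and the $n(P)$ indices of the blocks met by $P$. They stand for the points $\iota_i(x)$, $\iota_{i'}(x')$ and $p_j$ of the gluing. Neighbours are joined by an edge of weight $0$.

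We add one edge for each maximal excursion of $P$ away from the trace. Such an excursion lies in some $O_k$. It lifts to a path of the same length in $\D_k$, which has limits at both ends because $\D_k$ is complete. An end other than $x$ or $x'$ is a boundary point $b$ of $\D_k$. By (G2), $\iota_k^\tau(b)=\Lambda_t^\tau(u)$ and $\iota_k(b)=\Lambda_t(u)$ for the same pair $(t,u)$. By \eqref{eq:birth} and \eqref{eq:block}, there is $j\in\mathcal J(\iota^\tau_k(b))$ with $d(\iota_k(b),p_j)\le C\varpi$. The edge joins the two vertices attached in this way to the ends, and its weight is the length of the excursion. Since $\iota_k$ is $1$-Lipschitz, the two points joined by any edge are at distance at most its weight plus $C\varpi$.

Let $\mathcal C$ be the component of $x$ in this graph, and suppose that $x'\notin\mathcal C$. The first excursion then ends in a block indexed by $\mathcal C$. Let $\sigma$ be the supremum of the times at which $P$ lies in such a block. Then $P(\sigma)\in\overline{E_j}$ for some $j\in\mathcal C$. So $\mathcal J(P(\sigma))$ contains $j$ or $j+1$, and by Step 2 it is contained in $\mathcal C$. If an excursion starts at $\sigma$, its other end is attached to $\mathcal C$. This contradicts either the definition of $\sigma$ or $x'\notin\mathcal C$. Otherwise, $P$ visits a fixed block $E_{j'}$ at times decreasing to $\sigma$. Then $j'$ or $j'+1$ is in $\mathcal J(P(\sigma))$, so $j'\in\mathcal C$, which is again a contradiction.

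Hence there is a self-avoiding route from $x$ to $x'$. It has at most $n(P)+1$ edges, and uses each excursion at most once. Therefore
\[
d(\iota_i(x),\iota_{i'}(x'))\le\len(P)+C\varpi\,(n(P)+1).
\]
Since $C\varpi\le\delta^{1-3\kappa}$ for small $\tau$, the proof is complete.
\end{proof}

\section{Uniqueness and convergence}\label{sec:main}
We can now prove the two main theorems.

\begin{theorem}\label{th:glue}
Let $c\in\R$ and let $T\ge1$ be an integer. There is a measurable function $\mathbf X_{c,T}(\mathscr D)$ of the data which is almost surely a gluing of $\mathscr D$ and which, without its curve $\Gamma$, is distributed as the Brownian half-plane. Any random decorated space with these two properties is almost surely equal to $\mathbf X_{c,T}(\mathscr D)$.
\end{theorem}
\begin{proof}
Proposition \ref{prop:lim}, applied to shifted SLE$_6$, provides a random gluing with the required law. It suffices to show that any two such gluings $\mathbf X,\mathbf X'$ of the same data coincide almost surely. Measurability then follows by taking them conditionally i.i.d.\ given $\mathscr D$. We realize shifted SLE$_6$ with the data $\mathscr D$, as in Section \ref{sec:comp}.

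Let $\mathcal X$ be the disjoint union of the $\D_i$, $i\ge0$, with the measure $m=\sum_i\Vol_i$. Add to it a point $o$ standing for the root. Pulling back the distances of $\mathbf X$, $\mathbf X'$ and $D_h$ gives pseudo-distances $d$, $d'$ and $d^\tau$. Fix an integer $q\ge1$ and put
\[
F(x,y)=\big(q-d(o,x)-d(x,y)\big)_+ .
\]
Define $F'$ and $F^\tau$ in the same way. Let $\Phi$ be the integral of the same expression over $X\times X$ against $\mu\otimes\mu$, and let $\Phi^\tau$ be its analogue for the wedge. These variables are finite and have the same law. By (G3),
\begin{equation}\label{eq:Phi}
\Phi\ge\iint F\dd m\dd m,\qquad\Phi^\tau=\iint F^\tau\dd m\dd m .
\end{equation}

The function $F^\tau$ vanishes unless both points lie in $B^\tau=\{d^\tau(o,\cdot)\le q\}$. The law of $v_\tau=m(B^\tau)$ does not depend on $\tau$. Let $g^\tau$ be the pull-back of $1\wedge(D_\tau-D_h)$. For $i\ge1$, set
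\[
\epsilon_i=d(\Gamma(0),\Gamma(t_i))+\diam\D_i,\qquad\epsilon^\tau_i=D_h(0,\Gamma^\tau(t_i))+\diam\D_i .
\]
Every point $x_0$ of $\D_i$ satisfies $d(o,x_0)\le\epsilon_i$ and $d^\tau(o,x_0)\le\epsilon_i^\tau$. So for small $\tau$, Proposition \ref{prop:comp} and the triangle inequality give, for interior points $x,y$ and $x_0\in\D_i$,
\[
(F^\tau-F)_+(x,y)\le q\big(\epsilon_i+\epsilon_i^\tau+g^\tau(x_0,x)+g^\tau(x,y)\big).
\]
We integrate over $x,y\in B^\tau$ and average over $x_0$. If $\epsilon^\tau_i\le1$ then $\D_i\subset B^\tau$, and if $\epsilon_i^\tau>1$ we use the trivial bound $qv_\tau^2$. Thus, almost surely for small $\tau$,
\begin{equation}\label{eq:e}
\iint(F^\tau-F)_+\dd m\dd m\le e_\tau:=q\inf_{i\ge1}\Big[(\epsilon_i+\epsilon_i^\tau)v_\tau^2+I_\tau\Big(1+\frac{v_\tau}{\Vol_i(\D_i)}\Big)\Big].
\end{equation}
The right-hand side is a random variable, and it tends to $0$ in probability. Indeed, choose for $i$ the largest jump before a small time. Then $\epsilon_i+\epsilon_i^\tau$ is small with high probability, uniformly in small $\tau$, by the equicontinuity following \eqref{eq:tip}. With this choice fixed, Proposition \ref{prop:cheap} handles the second term.

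By \eqref{eq:Phi} and \eqref{eq:e}, $(\Phi^\tau-\Phi)_+\to0$ in probability. Since $\arctan\Phi^\tau$ and $\arctan\Phi$ have the same mean, $\Phi^\tau-\Phi\to0$ in probability. Choose a subsequence along which $\Phi^\tau\to\Phi$ and $e_\tau\to0$ almost surely, for all $q$ and for both gluings. Along it,
\[
\iint|F^\tau-F|\dd m\dd m\le2e_\tau+\Phi-\Phi^\tau\longrightarrow0,
\]
and likewise for $F'$. Hence $F=F'$ almost everywhere, and $\Phi=\iint F\dd m\dd m$.

As $q$ is arbitrary, the second identity forces equality in (G3). In particular, the image of $\mathcal X$ is dense in each gluing. By continuity, the first identity gives $d(o,x)+d(x,y)=d'(o,x)+d'(x,y)$ for all $x,y\in\mathcal X$. Taking $y=x$, we deduce that $d=d'$. We obtain an isometry between $\mathbf X$ and $\mathbf X'$ which preserves the volume and commutes with the maps $\iota_i$.

This isometry preserves $\Gamma$, because $\Gamma(t_i)=\iota_i(\partial_i(0))$ and the $t_i$ are dense. It also preserves $\Lambda$. To see this, let $y\le0$, and let $t$ be the first time at which $L_t\le y$. By (G1) and (G2), $\Lambda(y)$ equals $\iota_0(\partial_0(y-L_T))$ if there is no such time in $[0,T]$. It equals $\iota_i(\partial_i(L_{t_i-}-y))$ if $t=t_i$ is a jump time of $L$, and $\Gamma(t)$ otherwise. The right half of the boundary is handled in the same way.
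\end{proof}

\begin{theorem}\label{th:conv}
Consider a nearest-neighbour peeling exploration satisfying \eqref{eq:H}. As $\ve\to0$,
\[
\big(\mathfrak H,D,\Vol,\Lambda,(\Gamma^{(\ve)}(\ve^{-3}t))_{t\ge0}\big)
\]
converges in distribution for the local GHPU topology, jointly with $(L^\ve,R^\ve)$ and with the hulls and volumes of Theorem \ref{th:MR}. The limiting law depends only on $c$. Stopped at an integer time $T$, the limit is $\mathbf X_{c,T}(\mathscr D)$, which is also the limit of shifted SLE$_6$ as $\tau=2^{-n}\to0$. If $c=0$, the limit is a $\sqrt{8/3}$-quantum wedge decorated by an independent SLE$_6$ in quantum natural time.
\end{theorem}
\begin{proof}
Tightness was proved in Section \ref{sec:lim}. Fix $T$. By Proposition \ref{prop:lim} and Theorem \ref{th:glue}, every subsequential limit of either family, stopped at time $T$, has the law of $(\mathbf X_{c,T}(\mathscr D),\mathscr D)$. Letting $T\to\infty$ determines the law of the whole limit. If $c=0$, then by the domain Markov property shifted SLE$_6$ is an ordinary SLE$_6$ independent of $h$, for every $\tau$.
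\end{proof}

\section{Dependence of the drifted curve on the field}\label{sec:dep}
This last section is devoted to the following result.

\begin{theorem}\label{th:dep}
Let $c\neq0$. Let $h$ be any embedding of the $\sqrt{8/3}$-quantum wedge in $(\HH,0,\infty)$. Let $\Gamma$ be a curve such that $(\overline\HH,D_h,\mu_h,\Lambda_h,\Gamma)$ has the limiting law of Theorem \ref{th:conv}. Then $\Gamma(\R_+)\cap\R$ is not independent of $h$.
\end{theorem}

As before, we take $c>0$. The idea is that the drift creates a typical quantum length for the gaps between the points where $\Gamma$ hits $\R_+$. A set independent of $h$ cannot have this feature. Note that $R_t\to-\infty$, and let $\mathcal Z$ be the closure of $\{-\inf_{[0,t]}R:t\ge0\}$.

\begin{lemma}\label{lem:hit}
Almost surely, $\{z\ge0:\Lambda(z)\in\Gamma(\R_+)\}=\mathcal Z$.
\end{lemma}
\begin{proof}
If $z\in\mathcal Z$, then $-z=R_t=\inf_{[0,t]}R$ for some $t$, possibly of the form $t_i-$. So $\Lambda(z)=\Gamma(t)$ by (G1).

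If $z\notin\mathcal Z$, then $R_{t_i}<-z<\inf_{[0,t_i)}R$ for some $i$. Take $T>t_i$, and use the almost sure approximation by peeling from the proof of Proposition \ref{prop:lim}. The point $\Lambda^n(z)$ lies on the boundary curve of the $i$-th hull, inside the open arc which belongs to the boundary of $\mathfrak H$. The hull touches the rest of $\mathfrak H$ only along the complementary arc. Inside the hull, the exploration curve stays within distance $\ve$ of that complementary arc. So the distance from $\Lambda^n(z)$ to the curve is at least its intrinsic distance in the hull to the complementary arc, minus $\ve$. This bound converges to the distance in $\D_i$ from a boundary point to a closed boundary arc not containing it, which is positive. Hence $\Lambda(z)\notin\Gamma([0,T])$ for all large $T$.
\end{proof}

\begin{lemma}\label{lem:lln}
There is a constant $M$ such that, almost surely, $\mathcal Z$ has the following property.
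\begin{itemize}
\item[$(\star)$] For all large $x$ and every interval $I\subset[0,x]$ of length at least $x^{4/5}$, the gaps contained in $I$ with lengths in $[1/M,M]$ cover at least $3/4$ of $I$.
\end{itemize}
\end{lemma}
\begin{proof}
We have $\log\E[e^{\lambda R_1}]=b\lambda^{3/2}-c\lambda$ for some $b>0$, and the positive root is $\lambda_0=(c/b)^2$. The set $\mathcal Z$ is the closed range of the descending ladder height subordinator $\sigma$. By \cite[Chapter VII]{Ber}, its Laplace exponent is proportional to
\[
\frac{b\lambda^{3/2}-c\lambda}{\lambda-\lambda_0}=\frac{b\lambda}{\sqrt\lambda+\sqrt{\lambda_0}} .
\]
So $\sigma$ has no drift, no killing, and finite moments of all orders below $3/2$. Choose $M$ so that the jumps with sizes in $[1/M,M]$ carry a fraction $p>3/4$ of the mean. By the Marcinkiewicz--Zygmund law of large numbers, both $\sigma_t$ and the sum of these jumps up to time $t$ equal their means up to $o(t^{3/4})$. The corresponding gaps therefore cover a length $px+o(x^{3/4})$ of $[0,x]$, which implies $(\star)$.
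\end{proof}

Let $h_0$ be the circle-average embedding of the wedge, and write $\nu=\nu_{h_0}$. Recall from \cite[Section 4.2]{DMS} that $h_0$ is the sum of two independent parts. The radial part is $(-\gamma+o(1))\log|z|$ as $|z|\to\infty$. The lateral part is the projection of a free-boundary Gaussian free field on the functions with mean zero on each semicircle centred at $0$. Its law is invariant under dilations. We consider the \emph{windows}
\[
I_{n,k}=e^n\big(1+n^{-2}[2k,2k+1]\big)\subset[e^n,2e^n],\qquad 0\le k<n^2/2 .
\]

\begin{lemma}\label{lem:mass}
Almost surely, as $n\to\infty$, we have $\nu([0,2e^n])\le e^{n/3+o(n)}$ and $\min_k\nu(I_{n,k})\ge e^{n/3-o(n)}$. Moreover, the largest mass of an interval of length $e^{-39n}$ in $[e^n/2,4e^n]$ tends to $0$.
\end{lemma}
\begin{proof}
Since $\frac\gamma2(Q-\gamma)=\frac13$, the image of $\nu$ under $x\mapsto e^{-n}x$ is $e^{n/3+o(n)}\bar\nu_n$ on $[1/2,4]$, with a uniform $o(n)$. Here $\bar\nu_n$ is the chaos measure of the dilated lateral part, whose law does not depend on $n$. The standard moment bounds \cite{RV} give
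\[
\E[\bar\nu_n(J)^p]\le C_p|J|^{5p/3-2p^2/3}\qquad\text{for $p<3/2$ and intervals }J\subset[1/2,4].
\]
Markov's inequality and the Borel--Cantelli lemma give the first two claims, with $p=1$ and $p=-1$. For the third, cut $[1/2,4]$ into intervals of length $e^{-40n}$ and take $p=5/4$. The probability that one of them has $\bar\nu_n$-mass above $e^{-n}$ is $O(e^{-5n/3+5n/4})$, which is summable.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:dep}]
Write $h=h_0(A\,\cdot)+Q\log A$, where $A>0$ is a function of $h$. Suppose that $E=\Gamma(\R_+)\cap\R_+$ is independent of $h$. By Lemmas \ref{lem:hit} and \ref{lem:lln} and Fubini's theorem, we can fix a \emph{deterministic} closed set $E$ such that, almost surely, $\{\nu([0,Ax]):x\in E\}$ satisfies $(\star)$.

For $B>0$, call a window $I$ \emph{$B$-good} if more than half of $\nu(I)$ is carried by gaps of the dilated set $BE$ which are contained in $I$ and have mass in $[1/(2M),2M]$.

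We first take $B$ deterministic and $n\ge2$. For each $k$, take a smooth bump equal to $1$ near $I_{n,k}$, and supported in the open half-disk of radius $|I_{n,k}|$ with the same centre. We choose all the bumps to be translates and dilates of a single function. Let $\phi_k$ be the bump minus its mirror image in the imaginary axis. The $\phi_k$ have disjoint supports and mean zero on semicircles. Their Dirichlet energy does not depend on $n$ or $k$. Hence $h_0=h'+\sum_k\xi_k\phi_k$, where the $\xi_k$ are i.i.d.\ centred Gaussians of fixed variance, independent of $h'$.

On $I_{n,k}$ we have $\nu=e^{\gamma\xi_k/2}\nu_{h'}$. So, given $h'$, whether this window is $B$-good depends only on $\xi_k$. If it is $B$-good for two values $\xi$ and $\xi'$, the two families of gaps have a common member, and thus $e^{\gamma|\xi-\xi'|/2}\le4M^2$. The conditional probability of being $B$-good is therefore at most some $p_0<1$, depending only on $M$. All windows of level $n$ are $B$-good with probability at most $p_0^{n^2/2}$. Let $\mathcal A_n=e^{-41n}\mathbb Z\cap(0,n]$. By a union bound and the Borel--Cantelli lemma, almost surely for large $n$,
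\begin{equation}\label{eq:none}
\text{there is no $B\in\mathcal A_n$ for which all windows of level $n$ are $B$-good.}
\end{equation}

On the other hand, $(\star)$ and Lemma \ref{lem:mass} show that, for large $n$, every window $I$ of level $n$ has at least $3/4$ of its mass in gaps of $AE$ contained in $I$, with masses in $[1/M,M]$. Let $A_n$ be a point of $\mathcal A_n$ closest to $A$. Replacing $A$ by $A_n$ moves the endpoints of these gaps by at most $e^{-39n}$. By Lemma \ref{lem:mass}, their masses change by $o(1)$, uniformly. Each of them thus keeps a mass in $[1/(2M),2M]$, and at least $9/10$ of its former mass. All but the first and the last remain in $I$. Since $\min_k\nu(I_{n,k})\to\infty$, all windows of level $n$ are $A_n$-good for large $n$. This contradicts \eqref{eq:none}.
\end{proof}

\end{document}
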